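\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\gap{\operatorname{gap}}

\begin{document}

\title{Flat deformations and quantum Hall gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use flat deformations of relations in a Grassmann algebra to control spectral gaps. The gap of Haldane's Hamiltonian for the Laughlin state at filling $1/3$ is shown to have the same large flux limit on every compact Riemann surface. Together with a recent theorem for the round sphere, this proves Haldane's gap conjecture at this filling on the torus and in every genus. We also prove a gap on thin tori for the untruncated Hamiltonians of the fermionic Laughlin, Moore--Read and Read--Rezayi states.
\end{abstract}

\tableofcontents

\section{Introduction}

A set of relations $y_\alpha$ in anticommuting variables $x_j$ defines a Hamiltonian $H=\sum Y_\alpha^*Y_\alpha$, where $Y_\alpha$ is obtained from $y_\alpha$ by replacing the variables with annihilation operators. The kernel of $H$ is dual to the quotient algebra. The smallest nonzero eigenvalue of $H$ is called the gap. The model Hamiltonians of the fractional quantum Hall effect have this form, and Haldane's conjecture asserts that their gaps stay positive in large systems \cite{H,R,LNWY}.

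\subsection{A first example}

Take the single relation $y=x_1x_2+qx_3x_4$. At $q=0$ the gap is $1$, and there is a relation between relations, $x_1y=0$. For $q>0$ it is lost, because $x_1y=qx_1x_3x_4$. The ideal becomes larger, and the state with orbitals $1,3,4$ occupied acquires the small energy $q^2$. For $y=x_1x_2+qx_1x_3$ the dimension of the ideal does not change, and the gap is $1+q^2$.

A deformation is \emph{flat} if it preserves the dimensions of the graded components of the ideal. The example suggests that a small deformation keeps the gap when it is flat. The difficulty is to make this uniform in the number of variables.

\subsection{The Laughlin relation}

The Laughlin state at filling $1/3$ corresponds to the relation $\psi'(z)\psi(z)=0$ for an odd field $\psi$. It makes sense on any compact Riemann surface $\Sigma$. Fix a smooth area form on $\Sigma$ and Hermitian holomorphic line bundles $L,E$, with $L$ of positive curvature. Put $V_p=H^0(\Sigma,L^p\otimes E)$. Let $P$ be the orthogonal projector in $\Lambda^2V_p$ whose kernel consists of the sections vanishing to third order on the diagonal. Haldane's Hamiltonian is $\sum_{i<j}P_{ij}$, acting on $\bigoplus_N\Lambda^NV_p$. We prove that
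\begin{equation}\label{main}
\lim_{p\to\infty}\ \gap\Big(\sum_{i<j}P_{ij}\Big)=\gamma_0>\frac1{25},
\end{equation}
where $\gamma_0$ is the gap on the plane. In particular, the limit does not depend on the genus, the metric or the magnetic field.

\subsection{Connections with earlier work}

Our tools come from Feigin and Odesskii \cite{FO}. They deform relations by rescaling the generators, characterize flatness by the lifting of relations between relations, and compute in a functional realization. They do not consider Hamiltonians.

Gaps for truncated versions of Haldane's Hamiltonian on thin cylinders and tori were proved in \cite{NWY,WY}. For the full interaction on the round sphere, the conjecture at filling $1/3$ was proved in the preprint \cite{O} by estimating the normal ordered square of the Hamiltonian. See \cite{G,SK} for further lower bounds. The inequality $\gamma_0>1/25$ in (\ref{main}) relies on the statement of that theorem, which is not used anywhere else in this paper.

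Liu and Zhu \cite{LZ} obtain bounds for Landau levels multiplied by an envelope, using an auxiliary loss of fermions. Formula (\ref{loss}) below is a construction of the same kind. Shi and Xue \cite{SX} treat the full interaction at filling $1/3$ on thin tori, which overlaps with the case $\ell=3$ of Theorem 5.3. We know of no earlier gap theorem in genus at least two, or for the untruncated Hamiltonians of the non-Abelian states of \cite{MR,RR}.

\subsection{Plan of the paper and main results}

In Section 2 we fix notation and compute the square of a Hamiltonian with quadratic relations.

In Section 3 we write the Laughlin relation in terms of holomorphic functions.

In Section 4 we prove two general results. A flat deformation turns the planar gap into an inequality valid in every representation of the anticommutation relations (Theorem 4.1). Small flat deformations of monomial relations have a uniform gap (Theorem 4.2).

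In Section 5 we prove that the limiting gap is independent of the surface (Theorem 5.1) and deduce Haldane's conjecture in every genus (Theorem 5.2). We then prove a gap on thin tori at the fillings $1/\ell$, $\ell$ odd, and $k/(k+2)$ (Theorem 5.3).

In Section 6 we list what remains open.

\section{Notations and conventions}

{\bf Algebra $A$.} Let $A$ be the Grassmann algebra with generators $x_j$, $j\ge0$. Its component $A_{N,D}$ is spanned by the products of $N$ generators whose indices add up to $D$. The letters $C,c$ denote positive constants which may change from line to line.

{\bf Representations.} A representation is a Hilbert space with bounded operators $a_j$ such that $\{a_i,a_j\}=0$ and $\{a_i,a_j^*\}=\delta_{ij}$. Then $\|\sum t_ja_j\|^2=\sum|t_j|^2$. For $u\in A$ we write $u(a)$ for the result of substituting $a_j$ for $x_j$. The Fock representation $F=\bigoplus F_{N,D}$ is generated by a unit vector $|0\rangle$ killed by all $a_j$. The pairing of $A_{N,D}$ with $F_{N,D}$ given by $u(a)\Phi\in\C|0\rangle$ is perfect.

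{\bf Gap.} For $H\ge0$ let $\gap H$ be the infimum of the nonzero spectrum. It is the largest $\gamma$ with $H^2\ge\gamma H$. Gaps are always taken on the whole Fock space, so all bounds are uniform in the number of particles. If $cH\le H'\le CH$, then the kernels coincide and $c\gap H\le\gap H'\le C\gap H$.

{\bf Quadratic relations.} Consider finitely many operators $Y_m=\frac12\sum\beta^m_{ij}a_ia_j$, where the $\beta^m$ are finite skew-symmetric matrices. Put
$$H=\sum_m Y_m^*Y_m,\qquad S_{jm}=[a_j,Y_m^*]=\sum_i\overline{\beta^m_{ij}}\,a_i^*,\qquad G_{mn}=\langle0|Y_mY_n^*|0\rangle .$$

{\bf Lemma 2.1.} Let $\xi_n=Y_n\Psi$. Then $[a_j,H]\Psi=\sum_nS_{jn}\xi_n$ and
\begin{equation}\label{square}
\|H\Psi\|^2+\sum_{m,n}G_{mn}\langle\xi_m,\xi_n\rangle=\sum_j\Big\|\sum_nS_{jn}\xi_n\Big\|^2+\sum_{m,n}\|Y_m\xi_n\|^2 .
\end{equation}

{\bf Proof.} The first formula holds because $a_j$ commutes with $Y_n$. Since $\sum_j\{S_{jm}^*,S_{jn}\}=2G_{mn}$, we have
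$$[Y_m,Y_n^*]=\frac12\sum_j(S_{jm}^*S_{jn}-S_{jn}S_{jm}^*)=\sum_jS_{jm}^*S_{jn}-G_{mn}.$$
Substitute this into $\|H\Psi\|^2=\sum\langle\xi_m,Y_mY_n^*\xi_n\rangle$ and use $Y_n\xi_m=Y_m\xi_n$. $\Box$

\section{Functional realization}

Let $d\mu$ denote area divided by $\pi$. For $\kappa>0$ the functions $(\sqrt\kappa z)^k/\sqrt{k!}$ are orthonormal on $\C$ with respect to $\kappa e^{-\kappa|z|^2}d\mu$. In any representation put
$$\psi(z)=\sum_{j\ge0}a_j\frac{z^j}{\sqrt{j!}},\qquad Y(z)=\psi'(z)\psi(z)=\sum_{n\ge1}Y_n\frac{(\sqrt2z)^{n-1}}{\sqrt{(n-1)!}}.$$
Then $Y_n=y_n(a)$, where
$$y_n=\frac12\sum_{i+j=n}\beta_{ij}x_ix_j,\qquad \beta_{ij}=(i-j)\sqrt{\frac2n\,2^{-n}\binom ni}\quad(n=i+j).$$
We set $\beta_{00}=0$. The variance of the binomial distribution and its Gaussian upper bound give
\begin{equation}\label{beta}
\sum_{i+j=n}\beta_{ij}^2=2,\qquad |\beta_{ij}|\le Cn^{-1/4}e^{-c(i-j)^2/n}.
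\end{equation}
The planar Hamiltonian $H_0=\sum Y_n^*Y_n$ preserves each $F_{N,D}$. We put $\gamma_0=\gap H_0$. The vector $Y_1^*|0\rangle$ shows that $\gamma_0\le1$.

For a sequence of vectors $\xi=(\xi_n)_{n\ge1}$ of at most polynomial growth define
$$(S\xi)_j=\sum_i\beta_{ij}\,a_i^*\xi_{i+j}.$$
This series converges absolutely by (\ref{beta}).

{\bf Lemma 3.1.} The operator $S$ is bounded on square summable sequences, with a bound independent of the representation.

{\bf Proof.} Identify $\xi$ and $S\xi$ with vector valued entire functions, using the bases with $\kappa=2$ and $\kappa=1$ respectively. Then
$$(S\xi)(w)=2\int[\psi(w),Y(z)^*]\,\xi(z)e^{-2|z|^2}d\mu(z).$$
The commutator equals $e^{w\bar z}(\psi'(z)-\bar w\psi(z))^*$, and
$\|\psi'(z)-\bar w\psi(z)\|^2=(1+|z-w|^2)e^{|z|^2}$. Hence $\|(S\xi)(w)\|e^{-|w|^2/2}$ is at most the convolution of $\|\xi(z)\|e^{-|z|^2}$ with the integrable function $2(1+|z|^2)^{1/2}e^{-|z|^2/2}$. $\Box$

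Now let $\Sigma$ be a compact Riemann surface with a conformal metric, and let $L$ be a Hermitian holomorphic line bundle on it. Give $V=H^0(\Sigma,L)$ the squared norm $\int|f|^2d\mu$. On $\Lambda V$ put $\psi(x)=\sum a_jf_j(x)$, where $f_j$ is an orthonormal basis of $V$. Then $K(x,x')=\{\psi(x),\psi(x')^*\}$ is the Bergman kernel.

Since $\psi(x)^2=0$, the local expression $Y=\psi'\psi\,dz$ defines an operator valued holomorphic section of $L^2\otimes\Omega^1$. We set\footnote{The norm on $\Omega^1$ is normalized so that $dz$ has length one in the Euclidean plane. This is the short range interaction of \cite{TK}.}
\begin{equation}\label{HS}
H=2\int_\Sigma Y(x)^*Y(x)\,d\mu(x).
\end{equation}
Expand $Y$ in a basis of $H^0(\Sigma,L^2\otimes\Omega^1)$ orthonormal for $2\int|\cdot|^2d\mu$. This puts $H$ in the form of Lemma 2.1. The right hand side of (\ref{square}) becomes
\begin{equation}\label{rhs}
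\int\|[\psi(x),H]\Psi\|^2d\mu+2\int\|H^{1/2}Y(x)\Psi\|^2d\mu ,
\end{equation}
and $G$ is the matrix of the integral operator on $H^0(\Sigma,L^2\otimes\Omega^1)$ with kernel
\begin{equation}\label{Gker}
2\,(K\,\partial_z\partial_{\bar w}K-\partial_zK\,\partial_{\bar w}K).
\end{equation}

\section{Gaps of flat deformations}

\subsection{Quadratic relations on the plane}

An excited state $\Psi$ on a large surface may have very little energy in any given disc. Local estimates must therefore have errors that are small compared with this energy. For this reason we discard $\Psi$ and keep only the vectors $Y_n\Psi$, together with the relations between them.

{\bf Definition 4.1.} A sequence of vectors $\xi_n$ in a representation is \emph{compatible} with the relations $y_n$ if $\sum u_n(a)\xi_n=0$ for every finite identity $\sum u_ny_n=0$ in $A$.

{\bf Theorem 4.1.} Let $\xi$ be a compatible sequence in an arbitrary representation, and assume that $J^{-1}\sum_{n\le2J}\|\xi_n\|^2\to1$ as $J\to\infty$. Put
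$$\theta_3=\limsup_{J\to\infty}\frac1J\sum_{j<J}\|(S\xi)_j\|^2,\qquad
\theta_4=\limsup_{J\to\infty}\frac1J\sum_{n\le2J}\sum_{m\ge1}\|Y_m\xi_n\|^2 .$$
Then $\theta_3+\theta_4\ge1+\gamma_0$.

The proof uses a rescaling which fixes $x_0,\dots,x_J$ and slowly switches off the other generators. In this Subsection $o(1)$ refers to $J\to\infty$.

Let $M=J^{9/10}$. Let $h$ be the $C^1$ function which vanishes on $(-\infty,J]$, has second derivative $M^{-2}$ on $(J,J+M)$, and is affine on $[J+M,\infty)$. Put
$$c_j=e^{-h(j)},\qquad \omega_n=e^{-2h(n/2)},\qquad d_{ij}=h(i)+h(j)-2h\Big(\frac{i+j}2\Big),$$
$$\tilde\beta_{ij}=e^{d_{ij}}\beta_{ij},\qquad \tilde y_n=\frac12\sum_{i+j=n}\tilde\beta_{ij}x_ix_j .$$
The automorphism $x_j\mapsto c_jx_j$ sends $\tilde y_n$ to $\omega_ny_n$. Define $\tilde Y_n,\tilde H,\tilde S$ from $\tilde\beta$ as $Y_n,H_0,S$ were defined from $\beta$. Call a pair $(i,j)$ \emph{distant} if $|i-j|\ge M$ and $\min(i,j)\le J+M$.

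{\bf Lemma 4.1.} Let $\varepsilon_n=\sum_{i+j=n}|\tilde\beta_{ij}-\beta_{ij}|$. Then $|\beta_{ij}|\le|\tilde\beta_{ij}|$ and
$$\sum_{(i,j)\ \mathrm{distant}}(i+j)|\tilde\beta_{ij}|=o(1),\qquad \sum_n\varepsilon_n^2=o(1).$$

{\bf Proof.} Write $s=|i-j|$ and $n=i+j$. Since $0\le h'\le1/M$ and $0\le h''\le1/M^2$, we have $0\le d_{ij}\le\min(s/M,s^2/M^2)$.

For a distant pair $n\le4J+s$, so $s/n\ge J^{-1/10}/5$. For large $J$, (\ref{beta}) gives
$$|\tilde\beta_{ij}|\le Ce^{-csJ^{-1/10}}.$$
There are $O(J)$ distant pairs for each $s\ge M$, and $MJ^{-1/10}=J^{4/5}$. This proves the first estimate.

If $d_{ij}\ne0$, then $\min(i,j)<J+M$ and $\max(i,j)>J$. If such a pair is not distant, then $s<M$ and $2J-M<n<2J+3M$. By (\ref{beta}), these pairs contribute to $\varepsilon_n$ at most
$$Cn^{-1/4}\sum_s\frac{s^2}{M^2}e^{-cs^2/n}\le CJ^{5/4}M^{-2}.$$
Therefore $\sum\varepsilon_n^2\le CJ^{5/2}M^{-3}+o(1)=CJ^{-1/5}+o(1)$. $\Box$

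{\bf Lemma 4.2.} We have $\gap\tilde H\ge\gamma_0-o(1)$. Also $\|\tilde S-S\|=o(1)$, uniformly in the representation.

{\bf Proof.} Consider the maps $\Phi\mapsto(Y_n\Phi)_n$ and $\Phi\mapsto(\tilde Y_n\Phi)_n$ on the finite dimensional space $F_{N,D}$. Their difference has norm at most $(\sum\varepsilon_n^2)^{1/2}$. Their ordered singular values therefore differ by at most this amount.

The ranks of these maps are the dimensions of the components of degree $(N,D)$ in the ideals $(y_n)$ and $(\tilde y_n)$. The ideals differ by a graded automorphism, so the deformation is flat and the ranks are equal. Thus every nonzero singular value of the second map is at least $\sqrt{\gamma_0}-o(1)$, uniformly in $N,D$.

Finally, $\|\tilde S-S\|^2\le\sum_{i,j}|\tilde\beta_{ij}-\beta_{ij}|^2\le\sum\varepsilon_n^2$. $\Box$

{\bf Lemma 4.3.} Let $\mathcal K$ be a Hilbert space, and let $\tilde\xi$ be a square summable sequence in $F\otimes\mathcal K$ compatible with the $\tilde y_n$. Then
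$$\|\tilde S\tilde\xi\|^2+\sum_{m,n}\|\tilde Y_m\tilde\xi_n\|^2\ge(1+\gap\tilde H)\|\tilde\xi\|^2 .$$

{\bf Proof.} Fix $N,D$ and let $\zeta_n$ be the component of $\tilde\xi_n$ in $F_{N-2,D-n}\otimes\mathcal K$. By compatibility, the rule
$$\sum u_n\tilde y_n\mapsto\sum u_n(a)\zeta_n\in\mathcal K,\qquad u_n\in A_{N-2,D-n},$$
defines a linear map on a subspace of $A_{N,D}$. Extend it to all of $A_{N,D}$. The extension is the pairing with some $\Phi\in F_{N,D}\otimes\mathcal K$, and then $\zeta_n=\tilde Y_n\Phi$ for all $n$.

Apply (\ref{square}) to $\Phi$. We have $\|\tilde H\Phi\|^2\ge\gap\tilde H\cdot\|\zeta\|^2$. The matrix $G$ is diagonal, with entries $\frac12\sum_{i+j=n}\tilde\beta_{ij}^2\ge1$. This proves the inequality for $\zeta$. Different pairs $(N,D)$ make orthogonal contributions to every term, so we can sum over them. $\Box$

{\bf Proof of Theorem 4.1.} We may assume that $\theta_3,\theta_4$ are finite. Let $\mathcal H$ be the given representation. Let $a'_j$ be the annihilation operators of an auxiliary copy of $F$, and let $(-1)^N$ be its parity operator. The operators
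\begin{equation}\label{loss}
\tilde a_j=c_j\,(-1)^N\otimes a_j+\sqrt{1-c_j^2}\;a'_j\otimes1
\end{equation}
form a representation on $F\otimes\mathcal H$. The isometry $\iota v=|0\rangle\otimes v$ satisfies $\tilde a_j\iota=c_j\iota a_j$ for all $j$, and $\tilde a_j^*\iota=\iota a_j^*$ for $j\le J$.

Let $\mathcal K=\bigcap_j\ker\tilde a_j$. The closed subrepresentation generated by $\mathcal K$ is isomorphic to $F\otimes\mathcal K$. It contains $\bigcap_{j>k}\ker\tilde a_j$ for every $k$, because $\tilde a_0,\dots,\tilde a_k$ and their adjoints generate a full matrix algebra. The squared distance from $\iota v$ to this intersection is at most
$$\sum_{j>k}\|\tilde a_j\iota v\|^2\le\|v\|^2\sum_{j>k}c_j^2,$$
which tends to zero. So the image of $\iota$ lies in $F\otimes\mathcal K$.

Put $\tilde\xi_n=\omega_n\iota\xi_n$. If $\sum u_n\tilde y_n=0$, then $\sum\omega_nu_n(c_0x_0,c_1x_1,\dots)y_n=0$, and hence $\sum u_n(\tilde a)\tilde\xi_n=0$. Thus $\tilde\xi$ is compatible with the $\tilde y_n$. Let us estimate the three terms in Lemma 4.3.

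The sequence $\omega_n^2$ is nonincreasing, equals $1$ for $n\le2J$, and has sum $2J+O(M)$. Also $\tilde y_m(\tilde a)\tilde\xi_n=\omega_m\omega_n\iota Y_m\xi_n$. Summation by parts gives
\begin{equation}\label{abel}
\|\tilde\xi\|^2=J+o(J),\qquad \sum_{m,n}\|\tilde Y_m\tilde\xi_n\|^2\le\theta_4J+o(J).
\end{equation}

Next consider $S\tilde\xi$, formed with the operators $\tilde a_i^*$. Note that $\|\xi_n\|\le Cn$. By Lemma 4.1, the terms with distant $(i,j)$ contribute $o(1)$ in total, both to $S\tilde\xi$ and to $S\xi$.

For $j\le J-M$, the terms with $i\le J$ in $(S\tilde\xi)_j$ and in $\iota(S\xi)_j$ are equal, and all other terms are distant. For $j>J-M$, all terms with $i+j\le2J-4M$ are distant. The other terms come from the part of $\tilde\xi$ with $n>2J-4M$. This part has squared norm $o(J)$, by (\ref{abel}) and the assumption on $\xi$. By Lemma 3.1 so does its image under $S$.

Hence $\|S\tilde\xi\|^2\le\theta_3J+o(J)$. By Lemma 4.2 the same bound holds for $\|\tilde S\tilde\xi\|^2$. Lemmas 4.2 and 4.3 now give $(\theta_3+\theta_4)J\ge(1+\gamma_0)J-o(J)$. $\Box$

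\subsection{Deformations of monomial relations}

In this Subsection the indices run over $\Z$. For a finite set $t\subset\Z$, let $x_t$ be the product of the $x_j$, $j\in t$, in increasing order. Its \emph{weight} is $w(t)=\sum_{j\in t}j^2$. We allow infinite series of monomials of a fixed degree $(N,D)$, both in the algebra and as elements of ideals. Only finitely many monomials of a given degree have weight below a given bound. We write $|u|$ for the sum of the absolute values of the coefficients of $u$.

Let $\mathcal S$ be a family of $r$-element subsets of $\Z$ consisting of finitely many orbits under shifts. For $s\in\mathcal S$ let
\begin{equation}\label{ys}
y_s(q)=x_s+\sum_tc_{s,t}\,q^{w(t)-w(s)}x_t .
\end{equation}
Here $t$ runs over the $r$-element sets with the same sum as $s$ and $w(t)>w(s)$. We assume that the coefficients are shift invariant and $|c_{s,t}|\le C^{w(t)-w(s)}$. As in \cite{FO}, the rescalings $x_j\mapsto q^{j^2}x_j$ identify the ideals generated by (\ref{ys}) for all $q>0$.

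{\bf Definition 4.2.} A monomial $x_t$ is \emph{admissible} if $t$ contains no member of $\mathcal S$. The deformation (\ref{ys}) is \emph{flat} if its ideal contains no nonzero series of admissible monomials.

Fix a positive integer $Q$. Substitute $a_{j\bmod Q}$ for $x_j$, acting on the Fock space with $Q$ orbitals. Let $X_s,Y_s$ be the images of $x_s,y_s(q)$, and put $H(q,Q)=\sum Y_s^*Y_s$, where $s$ runs over $\mathcal S$ modulo shifts by $Q$.

{\bf Theorem 4.2.} If the deformation (\ref{ys}) is flat, then there are $q_0,Q_0,C>0$ such that $\gap H(q,Q)\ge1-Cq$ for $0<q\le q_0$ and all $Q\ge Q_0$.

The proof starts from two kinds of relations between the monomials $x_s$:

{\bf 1.} $x_jx_s=0$ for $j\in s$.

{\bf 2.} $ux_s-u'x_{s'}=0$ for distinct intersecting $s,s'$. Here $u=\pm x_{s'\setminus s}$ and $u'=\pm x_{s\setminus s'}$, with signs such that both products equal $x_{s\cup s'}$.

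We label these relations by $\sigma$ and write them as $\sum_su^0_{\sigma,s}x_s=0$. There are finitely many of them up to shifts. Put $w(\sigma)=j^2+w(s)$ in the first case and $w(\sigma)=w(s\cup s')$ in the second. Let $d(\sigma,s)$ be the distance from $s$ to the indices occurring in $\sigma$. Fix $q_1>0$ such that $|y_s(q_1)-x_s|\le1/2$ for all $s$.

{\bf Lemma 4.4.} Let the deformation be flat and $q\le q_1/4$. There are series $u_{\sigma,s}$, equivariant under shifts, such that
$$\sum_su_{\sigma,s}\,y_s(q)=0,\qquad |u_{\sigma,s}-u^0_{\sigma,s}|\le Cq\,2^{-d(\sigma,s)}.$$

{\bf Proof.} It suffices to treat one $\sigma$ from each orbit. The series $\sum u^0_{\sigma,s}y_s(q_1)$ has norm at most $1$, and all its monomials have weight greater than $w(\sigma)$. Write each of its nonadmissible monomials as $\pm x_vx_s$, subtract the corresponding multiple of $x_vy_s(q_1)$, and repeat.

Each round at least halves the norm of the nonadmissible part. So the process converges, and the coefficients of the subtracted terms have total absolute value at most $2$. The limit is a series of admissible monomials in the ideal. It vanishes by flatness, and we obtain a relation at $q=q_1$.

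Now rescale $x_j\mapsto(q/q_1)^{j^2}x_j$ and divide by $(q/q_1)^{w(\sigma)}$. The coefficient of a subtracted term $x_vy_s$ is multiplied by $(q/q_1)^\delta$, where $\delta=w(v)+w(s)-w(\sigma)\ge1$. All terms have the same degree, so $\delta$ does not change if the origin is moved to an index of $\sigma$. This shows that $d(\sigma,s)^2\le\delta+C$. Therefore $(q/q_1)^\delta\le Cq\,2^{-d(\sigma,s)}$. $\Box$

{\bf Proof of Theorem 4.2.} On sequences $\xi=(\xi_s)$, with $s$ taken modulo $Q$, define
$$(T_q\xi)_\sigma=\sum_{s\in\mathcal S}u_{\sigma,s}(a)\xi_s,\qquad
(R_q\xi)_s=\sum_{s'\bmod Q}\big(Y_sY_{s'}^*-(-1)^rY_{s'}^*Y_s\big)\xi_{s'},$$
where $\sigma$ is also taken modulo $Q$. Define $T_0,R_0$ in the same way from $u^0$ and $X$. They are bounded uniformly in $Q$. Lemma 4.4 and the Schur test give $\|T_q-T_0\|\le Cq$.

The monomials of $y_s(q)$ of weight $w(s)+\delta$ have total norm at most $(q/q_1)^\delta$, and their indices lie within distance $\delta+C$ of $s$. Two monomials contribute to $R_q$ only if they share an index modulo $Q$. Hence the entry $(s,s')$ of $R_q-R_0$ has norm at most $Cq\,2^{-d(s,s')}$, with the distance measured in $\Z/Q$. So $\|R_q-R_0\|\le Cq$.

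Let $\xi_s=Y_s\Psi$ and $H=H(q,Q)$. Then $T_q\xi=0$, so $\|T_0\xi\|\le Cq\|\xi\|$. Since $Y_s\xi_{s'}=(-1)^rY_{s'}\xi_s$, we also have
\begin{equation}\label{R}
\|H\Psi\|^2=\langle\xi,R_q\xi\rangle+\sum_{s,s'}\|Y_s\xi_{s'}\|^2\ge\langle\xi,R_0\xi\rangle-Cq\|\xi\|^2 .
\end{equation}
Put $\zeta_s=X_sX_s^*\xi_s$. This is the part of $\xi_s$ in which all orbitals of $s$ are empty. The relations of the first kind give $\|\xi-\zeta\|\le\|T_0\xi\|\le Cq\|\xi\|$. Consequently $\|T_0\zeta\|\le Cq\|\xi\|$.

Take $Q_0$ larger than four times the diameter of every $s\in\mathcal S$. Then intersecting pairs modulo $Q$ come from intersecting pairs in $\Z$. Put $\eta_s=X_s^*\zeta_s$. If $s$ meets $s'$, then $X_s\zeta_{s'}=0$. If it does not, the entry $(s,s')$ of $R_0$ vanishes. Thus
$$\langle\zeta,R_0\zeta\rangle=\|\zeta\|^2+\sum2\operatorname{Re}\langle\eta_s,\eta_{s'}\rangle,$$
where the sum is over unordered pairs of distinct intersecting sets.

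Only the states with $s\cup s'$ occupied contribute to $\langle\eta_s,\eta_{s'}\rangle$, and $x_{s\cup s'}(a)$ is isometric on them. Therefore
$$2\operatorname{Re}\langle\eta_s,\eta_{s'}\rangle=2\operatorname{Re}\langle u(a)\zeta_s,u'(a)\zeta_{s'}\rangle\ge-\|u(a)\zeta_s-u'(a)\zeta_{s'}\|^2 .$$
The vector on the right is the component of $T_0\zeta$ for a relation of the second kind. So $\langle\zeta,R_0\zeta\rangle\ge\|\zeta\|^2-\|T_0\zeta\|^2$. Together with (\ref{R}) this gives $\|H\Psi\|^2\ge(1-Cq)\|\xi\|^2$. Since $\|\xi\|^2=\langle\Psi,H\Psi\rangle$, the theorem follows. $\Box$

\section{Gaps of quantum Hall Hamiltonians}

\subsection{The Laughlin state on Riemann surfaces}

{\bf 1. From surfaces to the plane.}

Let $(\Sigma_p,L_p)$ be a sequence of surfaces and bundles as in Section 3, with Bergman kernels $K_p$ and Hamiltonians $H_p$ given by (\ref{HS}). In this Subsection $o(1)$ refers to $p\to\infty$.

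{\bf Definition 5.1.} The sequence is \emph{asymptotically planar} if the following holds. Each point $b\in\Sigma_p$ is the center of a coordinate disc $|z|<R_p$ with a holomorphic frame $e$ of $L_p$, chosen measurably in $b$. Here $R_p\to\infty$, and:

{\bf (a)} the metric is $(1+o(1))|dz|^2$, and $|e|^2=(1+o(1))e^{-|z|^2}$;

{\bf (b)} in this frame $K_p(z,w)=e^{z\bar w}+o(1)$;

{\bf (c)} $|K_p(x,x')|\le Ce^{-c\,d(x,x')}$, and balls of radius $R\ge1$ have area at most $CR^2$.

The errors in (a), (b) are uniform in $b$ and locally uniform in $z,w$. The constants in (c) do not depend on $p$.

{\bf Example 5.1.} Let $L_p=L^p\otimes E$ on a fixed surface, as in Section 1.2. If $e^{-\varphi}$ is a local weight of $L$, use the metric $p\,\varphi_{\zeta\bar\zeta}|d\zeta|^2$. Choose coordinates and frames with $\varphi=|\zeta|^2+O(|\zeta|^3)$, take a frame of $E$ of length one at $b$, and put $z=\sqrt p\,\zeta$. This gives (a). Property (b) is the leading term of the expansion of the Bergman kernel near the diagonal \cite{DLM}. The kernel bound in (c) is the main estimate of \cite{MM}.

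{\bf Example 5.2.} Let $\Sigma_p$ be flat tori whose shortest closed geodesics have length tending to infinity. Let $L_p$ be any bundles with local weight $e^{-|z|^2}$. Then $K_p$ is the periodization of $e^{z\bar w}$, whose pointwise norm is $e^{-|z-w|^2/2}$. So (a), (b), (c) hold.

{\bf Theorem 5.1.} For every asymptotically planar sequence, $\lim\gap H_p=\gamma_0$.

We need three lemmas. Fix a free ultrafilter on the set of indices $p$, and denote limits along it by $\operatorname{Lim}$.

{\bf Lemma 5.1.} Let $f_p$ be holomorphic sections, with values in Hilbert spaces, of $L_p$ (put $\kappa=1$) or of $L_p^2\otimes\Omega^1$ (put $\kappa=2$). Assume that the numbers $\kappa\int\|f_p\|^2d\mu$ are bounded, with $\operatorname{Lim}$ equal to $\nu$. Let $f^b_{p,k}$ be the coefficient of $(\sqrt\kappa z)^k/\sqrt{k!}$ in the chart at $b$. Then the numbers $\nu_{p,k}=\int\|f^b_{p,k}\|^2d\mu(b)$ are bounded for each $k$, and
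$$\lim_{J\to\infty}\frac1J\sum_{k<\kappa J}\operatorname{Lim}\nu_{p,k}=\nu .$$

{\bf Proof.} Put $\pi_k(s)=\frac1{k!}\int_0^st^ke^{-t}dt$. For fixed $\rho$, property (a) gives
\begin{equation}\label{disc}
\kappa\int_{|z|^2<\rho}\|f_p\|^2d\mu=(1+o(1))\sum_k\pi_k(\kappa\rho)\|f^b_{p,k}\|^2 .
\end{equation}
This disc lies between metric balls of radii $\sqrt\rho\pm o(1)$. So the set of centers $b$ whose disc contains a given point has measure $\rho+o(1)$. Integration over $b$ gives
$$\operatorname{Lim}\sum_k\pi_k(\kappa\rho)\nu_{p,k}=\rho\nu ,$$
and shows that each $\nu_{p,k}$ is bounded.

Fix $0<\delta<1$. For $\rho=(1+\delta)J$, Chebyshev's inequality shows that $\pi_k(\kappa\rho)\to1$ as $J\to\infty$, uniformly in $k<\kappa J$. So the upper limit of our averages is at most $(1+\delta)\nu$. For $\rho=(1-\delta)J$ and $k\ge\kappa J$, a change of variable gives
$$\pi_k(\kappa\rho)\le\big((1-\delta)e^\delta\big)^{\kappa J}\pi_k(\kappa J).$$
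These $k$ contribute at most $((1-\delta)e^\delta)^{\kappa J}J\nu$, which tends to zero. Since $\pi_k\le1$, the lower limit is at least $(1-\delta)\nu$. $\Box$

{\bf Remark 5.1.} We shall use the following consequence of the Schur test. Suppose that operator valued kernels satisfy $\|T_p(b,x)\|\le Ce^{-c\,d(b,x)}$. Delete the points $x$ outside the disc $|z|<R$ around $b$. For large $p$ this changes the integral operator by a norm which tends to zero as $R\to\infty$. A change of the kernel by $o(1)$ inside this disc changes the operator by $o(1)$. By (a) and Cauchy's estimates, the bound (c) also holds for derivatives of $K_p$, taken at the centers of the charts.

{\bf Lemma 5.2.} The matrices $G$ of the Hamiltonians $H_p$ satisfy $\|G-1\|=o(1)$.

{\bf Proof.} Apply Remark 5.1 to the kernel (\ref{Gker}). By (b), in the chart at $b$ it tends to $2e^{2z\bar w}$. Up to the errors just described, $(Gf)(b)$ is therefore
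$$2\int_{|w|<R}f(w)e^{-2|w|^2}d\mu(w)=(1-e^{-2R^2})f(0).$$
Let $p\to\infty$ and then $R\to\infty$. $\Box$

Write $\psi(z)=\sum a_j^bz^j/\sqrt{j!}$ in the chart at $b$. The operators $a^b_j$ anticommute, and $\{a_i^b,a_j^{b*}\}=\delta_{ij}+o(1)$ by (b). The normalized Taylor coefficients of $Y$ in this chart are $Y_n^b=y_n(a^b)$.

Let $\Psi_p$ be unit eigenvectors of $H_p$ with bounded positive eigenvalues $\lambda_p$. Let $\mathcal H_p$ be the space of square integrable functions on $\Sigma_p$ with values in the Fock space of $\Sigma_p$, for the measure $\lambda_p^{-1}d\mu$. Let $\mathcal H$ be the ultraproduct of the $\mathcal H_p$, that is, the space of bounded sequences modulo those whose norms have $\operatorname{Lim}$ zero. The operators $a_j^b$ act pointwise in $b$ and make $\mathcal H$ a representation.

{\bf Lemma 5.3.} The functions $b\mapsto Y_n^b\Psi_p$ define vectors $\xi_n\in\mathcal H$ which satisfy the assumptions of Theorem 4.1. For these vectors $\theta_3+\theta_4\le1+\operatorname{Lim}\lambda_p$.

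{\bf Proof.} Lemma 5.1 for $f_p=\lambda_p^{-1/2}Y\Psi_p$ shows that the $\xi_n$ are defined and correctly normalized. They are compatible because the $a_j^b$ anticommute.

Let $\nu_3,\nu_4$ be the $\operatorname{Lim}$ of the two terms of (\ref{rhs}) for $\Psi_p$, divided by $\lambda_p$. By Lemmas 2.1 and 5.2 these quotients are bounded, and
$$\nu_3+\nu_4=1+\operatorname{Lim}\lambda_p .$$
We will show that $\theta_4\le\nu_4$ and $\theta_3=\nu_3$.

For fixed $m_0$, formula (\ref{disc}) with large $\rho$ gives
$\sum_{m\le m_0}Y_m^{b*}Y_m^b\le(1+o(1))H_p$. Hence
$$\sum_m\|Y_m\xi_n\|^2\le\operatorname{Lim}\lambda_p^{-1}\int\|H_p^{1/2}Y_n^b\Psi_p\|^2d\mu(b).$$
Lemma 5.1 for $f_p=\lambda_p^{-1/2}H_p^{1/2}Y\Psi_p$ now gives $\theta_4\le\nu_4$.

By Lemma 5.1 for $f_p=\lambda_p^{-1/2}[\psi,H_p]\Psi_p$, it remains to check that $(S\xi)_j$ is the class of the function
$$b\mapsto[a_j^b,H_p]\Psi_p=2\int[a_j^b,Y(x)^*]\,Y(x)\Psi_p\,d\mu(x).$$
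The commutator under the integral is
$\{a_j^b,\psi(x)^*\}\psi'(x)^*-\{a_j^b,\psi'(x)^*\}\psi(x)^*$, so Remark 5.1 applies. We restrict the integral to $|z|<R$. By (a) and (b) we replace the measure and the scalar anticommutators by their planar values. We also replace $\psi$ by its Taylor polynomial of degree $i_0$. By Cauchy's estimates on $|z|<2R$, the error of this last step tends to zero as $i_0\to\infty$, uniformly in $b$ and in large $p$. The integral becomes
$$\sum_{i\le i_0}\beta_{ij}\,\pi_{i+j-1}(2R^2)\,a_i^{b*}\,Y^b_{i+j}\Psi_p .$$
Pass to $\mathcal H$, then let $i_0\to\infty$, and then $R\to\infty$. By (\ref{beta}) and dominated convergence the result is $(S\xi)_j$. $\Box$

{\bf Proof of Theorem 5.1.} Let $u(a)^*|0\rangle$, $u\in A_{N,D}$, be a unit eigenvector of $H_0$ with eigenvalue $\lambda>0$. Choose points $b\in\Sigma_p$ and put $\Phi_p=u(a^b)^*|0\rangle$. By (c) we have $\|Y(x)\|\le C$ and $\|Y(x)\Phi_p\|\le Ce^{-c\,d(b,x)}$. So the integrals expressing $\langle\Phi_p,H_p\Phi_p\rangle$ and $\|H_p\Phi_p\|^2$ have uniformly small tails.

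By Wick's formula their integrands are polynomials in derivatives of $K_p$, and they converge locally uniformly to the planar ones. Thus the two quantities tend to $\lambda$ and $\lambda^2$. It follows that $\limsup\gap H_p\le\lambda$. Taking the infimum over $\lambda$ we get $\limsup\gap H_p\le\gamma_0$.

Now apply Lemma 5.3 with $\lambda_p=\gap H_p$. Theorem 4.1 gives $\operatorname{Lim}\lambda_p\ge\gamma_0$. Since the ultrafilter was arbitrary, $\lambda_p\to\gamma_0$. $\Box$

\bigskip

{\bf 2. Haldane's conjecture in every genus.}

We use the following result of \cite{O}. \emph{There is $\gamma>1/25$ such that, on the round sphere with any sufficiently large uniform magnetic flux, the operator $H=\sum_{i<j}P_{ij}$ satisfies $H^2\ge\gamma H$ on the whole fermionic Fock space.}

{\bf Theorem 5.2.} Formula (\ref{main}) holds for every $\Sigma,L,E$ and every smooth area form. Moreover, there is $\rho_0$ with the following property. On every flat torus with a uniform magnetic field whose closed geodesics are all longer than $\rho_0$ magnetic lengths, both $\sum P_{ij}$ and the operator (\ref{HS}) have gap greater than $1/25$.

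{\bf Proof.} On $\Lambda^2V$ the operator (\ref{HS}) has the same kernel as $P$, and its nonzero eigenvalues are those of $G$. For an asymptotically planar sequence, Lemma 5.2 therefore gives
$$(1-o(1))\sum P_{ij}\le H_p\le(1+o(1))\sum P_{ij}$$
for all particle numbers. By Theorem 5.1 the gap of $\sum P_{ij}$ tends to $\gamma_0$. The round spheres form such a sequence, so $\gamma_0\ge\gamma>1/25$.

Example 5.1 now proves (\ref{main}) when the area form is proportional to the curvature of $L$. In general the ratio of the two forms can be absorbed into the metric of $E$, which changes neither the inner product on $V_p$ nor $P$. If the statement about tori failed, we would obtain a sequence as in Example 5.2 contradicting Theorem 5.1. $\Box$

{\bf Remark 5.2.} Let $\Sigma$ have genus $g$, and let $\deg L_p=3(N+g-1)$ with $N$ large. By \cite{KZ} there are exactly $3^g$ independent zero modes with $N$ particles, and none with more particles. So this $3^g$-dimensional ground space is separated from the rest of the spectrum by more than $1/25$, and adding a particle costs more than $1/25$. On the torus the bound is uniform in the twists of the boundary conditions.

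\subsection{Laughlin and non-Abelian states on thin tori}

Consider a rectangular torus with $Q$ flux quanta and one side of length $\rho$ magnetic lengths. Put $q=e^{-2\pi^2/\rho^2}$. In the basis of theta functions the field is $\psi(z)=\sum_{j\in\Z}q^{j^2}a_{j\bmod Q}\,z^j$. For a shift invariant skew-symmetric polynomial $\phi$ in $r$ variables put
$$W_{\phi,n}(q)=\sum_t\phi(t)\,q^{w(t)-n^2/r}x_t,$$
where $t$ runs over the $r$-element sets with sum $n$. The pseudopotential Hamiltonians on the torus are \cite{LPT}
\begin{equation}\label{pseudo}
H=\sum_{n\bmod rQ}\ \sum_\phi W_{\phi,n}(q)^*\,W_{\phi,n}(q),\qquad x_j=a_{j\bmod Q}.
\end{equation}
Here $\phi$ runs over a basis, which may depend on $q$, of one of the following spaces.

{\bf Laughlin state at filling $1/\ell$,} with $\ell\ge3$ odd. Here $r=2$, and the space consists of the odd polynomials in $t_2-t_1$ of degree at most $\ell-2$.

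{\bf Read--Rezayi state at filling $k/(k+2)$.} Here $r=k+1$, and the space is spanned by the Vandermonde determinant $\Delta$. The case $k=2$ is the Moore--Read state.

Let $\mathcal S$ consist of the pairs of diameter less than $\ell$ in the first case, and of the $r$-element sets of diameter at most $r$ in the second.

{\bf Lemma 5.4.} In both cases the span of the $W_{\phi,n}(q)$ for fixed $n$ has a basis of the form (\ref{ys}), indexed by the sets $s\in\mathcal S$ with sum $n$. This deformation is flat.\footnote{This is a form of the known description of zero modes by admissible monomials, see \cite{FS}. The symmetrized products in the proof are those of \cite{CGT}.}

{\bf Proof.} In the first case there are $(\ell-1)/2$ such sets $s$. An odd polynomial of degree at most $\ell-2$ can be prescribed arbitrarily, and uniquely, at their diameters. Choose $\phi$ equal to $1$ at $s$ and to $0$ at the others. All remaining pairs with sum $n$ have larger weight, so after normalization we obtain (\ref{ys}).

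In the second case there is exactly one $s\in\mathcal S$ with sum $n$. Any other $r$-element set misses at least two integers between its extreme points. Let $i<j$ be the smallest and the largest of these integers. Replacing $i-1,j+1$ by $i,j$ preserves the sum and lowers the weight. So $s$ is the unique set of least weight, and we again obtain (\ref{ys}). In both cases the coefficients grow polynomially.

To prove flatness we use the functional realization at $q=1$. Pair $x_t$ with a skew-symmetric Laurent polynomial $f$ by taking the coefficient of $z^t=z_1^{t_1}\cdots z_N^{t_N}$. The pairings of $f$ with the elements $W_{\phi,n}x_v$ are proportional to the coefficients of
$$\phi(z_1\partial_1,\dots,z_r\partial_r)f\,\big|_{z_1=\dots=z_r}.$$
So $f$ annihilates the ideal if it vanishes on this diagonal to order greater than the degree of every $\phi$.

For each admissible $t=(t_1<\dots<t_N)$ we construct such a polynomial $f_t$, which contains $z^t$ and whose exponents lie in the convex hull of the permutations of $t$. Let $\delta=(0,1,2,\dots)$, and let $m_\nu$ denote a monomial symmetric Laurent polynomial. In the first case take $f_t=\Delta^\ell m_{t-\ell\delta}$.

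In the second case the sequence $\nu=t-\delta$ is nondecreasing, and $\nu_{i+k}-\nu_i\ge2$. Divide the variables into $k$ groups according to the index modulo $k$. To the group number $i$ assign the polynomial $\Delta^2m_{\nu^{(i)}-2\delta}$ in its variables, where $\nu^{(i)}=(\nu_i,\nu_{i+k},\dots)$. Let $g$ be the sum of all permutations of the product of these polynomials.

Among any $k+1$ variables two belong to the same group, so $g$ vanishes on the diagonal. In each summand the lexicographically highest monomial has a positive coefficient, and its exponent is a permutation of $\nu$. Hence $g$ contains $z^\nu$. All exponents of $g$ lie in the convex hull of the permutations of $\nu$. Thus $f_t=\Delta g$ has the required properties.

Suppose that the ideal contains a nonzero series of admissible monomials. Let $x_t$ be one of its monomials of least weight. By strict convexity of $w$, every exponent of $f_t$ other than the permutations of $t$ has smaller weight. So the series pairs nontrivially with $f_t$, which is a contradiction. $\Box$

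{\bf Theorem 5.3.} For each of the above states there is $\rho_1>0$ with the following property. For every $\rho<\rho_1$, the gap of the Hamiltonian (\ref{pseudo}) is bounded below by a positive constant independent of the number of particles and of the sufficiently large flux $Q$.

{\bf Proof.} The change of basis in Lemma 5.4 depends only on $q$ and on $n$ modulo $r$. So $c(q)H(q,Q)\le H\le C(q)H(q,Q)$, and Theorem 4.2 applies. $\Box$

\section{Conclusion and outlook}

By Theorem 5.1, the gap at filling $1/3$ is described by a single number $\gamma_0$. Any improvement of the Fock space bound on the plane or on large spheres carries over to all surfaces without loss.

Our results for tori leave out circumferences between $\rho_1$ and $\rho_0$. For $\ell\ge5$ and for the non-Abelian states we have proved a gap only on thin tori. We have not treated bosons, for which the annihilation operators are unbounded. It would be useful to extend Theorem 4.1 to relations of higher degree, since the Moore--Read gap on all surfaces would then be reduced to one inequality on the plane.

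\end{document}
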